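\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cond}[thm]{Condition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\SL{\mathrm{SL}}
\def\SO{\mathrm{SO}}
\def\bK{\mathbf{K}}
\def\Re{\operatorname{Re}}
\def\Tr{\operatorname{Tr}}
\def\Fr{\operatorname{Fr}}
\def\ord{\operatorname{ord}}
\def\vol{\operatorname{vol}}
\def\d{\mathrm{d}}
\def\bsl{\backslash}
\def\fo{\mathfrak{o}}
\def\fO{\mathfrak{O}}
\def\fg{\mathfrak{g}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\fa{\mathfrak{a}}
\def\cH{\mathcal{H}}
\def\cX{\mathcal{X}}
\def\cK{\mathcal{K}}
\def\ss{\mathrm{ss}}
\def\one{\mathbf{1}}

\begin{document}

\pagestyle{plain}
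\title[Zeta functions of unipotent classes]{On the zeta functions of
unipotent classes in the Arthur trace formula for split reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the local orbital zeta functions of the prehomogeneous vector
spaces attached to the unipotent classes of any split reductive group, for
every rational orbit and all but finitely many primes. The answer is a
uniform formula in terms of roots. It gives the unipotent orbital integrals
of the unit element and the Euler factors of all the corresponding Shintani
zeta functions. We express Arthur's coefficients by these Dirichlet series
for all rigid classes, and for the generic rational points of a family of
induced classes containing $F_4(a_3)$ and $E_8(a_7)$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The geometric side of the Arthur trace formula for a reductive group $G$
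over a number field $F$ is a linear combination of weighted orbital
integrals. Its coefficients reduce by descent to the numbers $a^G(S,u)$
attached to unipotent elements. These were obtained in \cite{Arthur2} by an
existence argument, which does not give their values.

Hoffmann and Wakatsuki \cite{HW} determined the coefficients for the
symplectic groups of rank two, where they found the Shintani zeta function
of binary quadratic forms. Binary cubic forms play the same role for $G_2$
\cite{FHW}. Chaudouard \cite{Ch1,Ch2} has now determined all coefficients
for $\GL(n)$, where Dedekind zeta functions suffice. According to the
program of \cite{Hoffmann}, a general unipotent class should be governed by
the zeta function of a prehomogeneous vector space. Such a zeta function is
a sum of Euler products (cf.~\cite{Saito2}). Their factors are the
\emph{local orbital zeta functions}. These are integrals over a single
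rational orbit, and so are finer than Igusa's zeta function.

The local orbital zeta functions have been computed one family at a time.
The known cases include symmetric matrices \cite{IS,Saito1}, binary cubic
forms \cite{DW}, pairs of ternary quadratic forms \cite{Nakagawa,ODorney},
and the nilpotent classes of $\GL(n)$ \cite{Ch1,Mellit}. For unipotent
orbital integrals there are explicit results in small rank, such as
\cite{Assem}, and general algorithms, such as \cite{Tsai}. We know of no
earlier formula for the individual orbits of, say, the space that
parametrizes quintic rings.

In this paper we compute the local orbital zeta functions for all split
groups, all unipotent classes and all rational orbits, provided that the
residue characteristic exceeds three times the Coxeter number. We then
identify certain values and constant terms of the resulting Dirichlet series
with Arthur's coefficients. For $F_4$ and $E_8$ one obtains coefficients
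which are sums over quartic and quintic algebras.

The local proof has three steps. First, a rational orbit determines a point
of the building, as in \cite{BM,DeBacker}, and we cut the set of lattices
into the cells of Goresky, Kottwitz and MacPherson \cite{GKM}. These cells
were applied to orbital integrals in \cite{Tsai}. Second, the stabilizer of
the orbit may be non-compact, and then the sum over the cells diverges. We
show that it converges $p$-adically, and that its $p$-adic sum is the
required integral for Serre's Euler--Poincar\'e measure. Third, the cells
lie over varieties studied by De Concini, Lusztig and Procesi \cite{DLP}.
Their results and those of \cite{BS,Shoji} allow us to count the points of
these varieties by the Atiyah--Bott formula. The outcome resembles a limit
of the vertex functions of \cite{Okounkov}, which are not used in the proof.

We do not determine all coefficients $a^G(S,u)$. In general they also
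involve weight factors coming from parabolic subgroups other than the
canonical one, and these are not computed here.

\subsection{Basic objects}\label{1s1}

Let $G$ be a split connected reductive group over $\Z$ with Lie algebra
$\fg$. Fix a split maximal torus $M_0$ and a Borel subgroup containing it.
Let $X$ be the cocharacter lattice of $M_0$, let $R$ be the set of roots,
and let $c$ be the largest Coxeter number of a simple factor of $G$.

Let $O\ne\{0\}$ be a geometric nilpotent orbit and $h\in X$ its dominant
Dynkin cocharacter. We set $R_i=\{\alpha\in R\mid\alpha(h)=i\}$ and write
$\fg=\bigoplus\fg_i$ for the grading by $h$. The canonical parabolic
subgroup $Q=LU$ has Lie algebra $\fg_{\ge0}$, and its Levi component $L$ has
Lie algebra $\fl=\fg_0$. The group $L$ acts on
\[ V=\fg_2 \]
with the open orbit $V^\ss=V\cap O$. The stabilizer $L_x$ of $x\in V^\ss$ is
reductive, but need not be connected. We call $x$ \emph{elliptic} over a
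field if the center of the identity component $L_x^0$ contains no
non-trivial split torus.

Let $\Delta_1,\dots,\Delta_r$ be the basic relative invariants of $(L,V)$,
normalized as primitive polynomials over $\Z$, and let $\chi_1,\dots,\chi_r$
be their characters. For $s=\sum s_i\chi_i$ with $s_i\in\C$ we write
\[
|v|^s=\prod_i|\Delta_i(v)|^{s_i},\qquad |l|^s=\prod_i|\chi_i(l)|^{s_i}
\qquad(v\in V^\ss,\ l\in L).
\]
We also regard $s$ as a linear form on $X_\R$. Two special values of $s$ are
\[
\kappa=\sum_{\beta\in R_2}\beta\qquad\text{and}\qquad
s_0=\sum_{\beta\in R_1\cup R_2}\beta .
\]
The measure $|v|^{-\kappa}\,\d v$ on $V^\ss$ is $L$-invariant.

Let $F$ be a $p$-adic field with ring of integers $\fO$ and residue field
$k$ of order $q$. For $x\in V^\ss(F)$ the local orbital zeta function is
\begin{equation}\label{1e1}
Z_x(s)=\int_{L_x(F)\bsl L(F)}\one_{V(\fO)}(l^{-1}x)\,|l^{-1}x|^s\,
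\frac{\d l}{\d\mu}.
\end{equation}
Here $L(\fO)$ has volume $1$. If $x$ is elliptic, $\mu$ is the
Euler--Poincar\'e measure of $L_x(F)$ (Section~\ref{2s2}), which has total
mass $1$ when $L_x(F)$ is compact. For other $x$ it is fixed in
Section~\ref{3s5}. Up to a constant factor, $Z_x(s)$ is the integral of
$|v|^{s-\kappa}$ over $L(F)x\cap V(\fO)$, so it converges when all $\Re s_i$
are large.

\subsection{Summary of results}\label{1s2}

Assume $p>3c$. In Section~\ref{3s1} we attach to the orbit of $x$ a rational
cocharacter $\eta\in X_\Q$ and an element $\sigma\in M_0(\C)$ of finite
order. They play the roles of inertia and Frobenius. For $a\in\R$ and
$z\in\C^\times$ we set
\[
\gamma(a,z)=\begin{cases}
1&\text{if $a\ge0$,}\\
q^{\lceil-a\rceil-1}&\text{if $a<0$ and $a\notin\Z$,}\\[2pt]
q^{-a-1}\,\dfrac{z-q}{z-1}&\text{if $a<0$ and $a\in\Z$.}
\end{cases}
\]

\begin{thm}\label{1t1}
Let $p>3c$, and let $x\in V^\ss(F)$ be elliptic with parameters
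$(\eta,\sigma)$. Then
\begin{equation}\label{1e2}
Z_x(s)=\sum_{\nu\in\eta+X}q^{-s(\nu)}\,
\frac{\prod_{\alpha\in R_0}\gamma(\alpha(\nu),\alpha(t))}
     {\prod_{\beta\in R_2}\gamma(\beta(\nu),\beta(t))}\;\Bigg|_{t=\sigma}.
\end{equation}
In particular, $Z_x(s)$ is a rational function of $q$ and the $q^{-s_i}$
which depends only on the root datum and on $h$, $\eta$, $\sigma$.
\end{thm}

The right-hand side is read as follows. Let $\bar W$ be generated by the
reflections in the roots $\alpha\in R_0$ with $\alpha(\eta)\in\Z$. The terms
in one $\bar W$-orbit are added before $t$ is specialized. The result is a
finite sum of multiple geometric series, and each of them is replaced by the
corresponding rational function, whether or not it converges. The finite
expression is written out in Theorem~\ref{3t}.

Non-elliptic points reduce to elliptic points of a Levi subgroup
(Proposition~\ref{3p2}). There is one case in which $\sigma$ may be
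undefined, namely when $O$ has a component of type $E_8(b_6)$ and
$q\equiv2\pmod3$. Theorem~\ref{3t} holds in that case too. The value
$Z_x(s_0)$ is the orbital integral of $\one_{G(\fO)}$ over the class of
$\exp x$ (Section~\ref{3s5}).

Now let $F$ be a number field and $G$ semisimple. For a finite set $S$ of
places and an $L(F_S)$-orbit $\fo$ in $V^\ss(F_S)$, Section~\ref{4s} defines
the Shintani zeta function $\xi^S(s;\fo)$. It is a sum over the
$L(F)$-orbits in $\fo\cap V(F)$ of a volume times a product of the above
factors. If the stabilizers are finite, then
\begin{equation}\label{1e3}
\xi^S(s;\fo)=c_\fo\sum_{x\in L(F)\bsl(\fo\cap V(F))}\frac1{|L_x(F)|}
\prod_{v\notin S}Z_{x,v}(s),
\end{equation}
where the constant $c_\fo>0$ comes from the measures at $S$.

Let $P=MN$ be a parabolic subgroup and $O'$ a nilpotent orbit of $M$ which
induces $O$ in the sense of \cite{LS}. We say that $u\in\exp O(F)$ is
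\emph{$S$-induced} from $(M,O')$ if its $G(F_S)$-class meets
$\exp(O'(F_S))N(F_S)$ for some such $P$. The measures in the next theorem
are those of Sections~\ref{4s1} and~\ref{5s1}.

\begin{thm}\label{1t2}
There is a finite set $S_0$ of places, depending only on $G$ and $F$, with
the following property. Let $S\supset S_0$, $x\in V^\ss(F)$, $u=\exp x$ and
$\fo=L(F_S)x$.
\begin{enumerate}
\item[(i)] If $u$ is not $S$-induced from a proper Levi subgroup, then
$\xi^S(s;\fo)$ converges at $s_0$, and
\[ a^G(S,u)=\xi^S(s_0;\fo). \]
\item[(ii)] Suppose that $\fg_1=0$, that $Q$ is maximal, and that $u$ is
$S$-induced from no pair with $M\ne G$ except the conjugates of $(L,\{0\})$.
Then $\xi^S((1+z)s_0;\fo)$ converges for $\Re z>0$, continues
meromorphically to a neighborhood of $z=0$, and satisfies
\[ \xi^S((1+z)s_0;\fo)=\frac{\vol_L}{z}+a^G(S,u)+O(z). \]
\end{enumerate}
\end{thm}

Part (i) applies to every rational point of a rigid class. It follows
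quickly from Arthur's results, and what is new in it is the evaluation of
the series. Part (ii) applies to $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$, for
$x$ outside a thin set and $S$ large (Proposition~\ref{5p}). The sum
\eqref{1e3} then runs over \'etale algebras of degree $3$, $4$ and $5$,
respectively. The first of these three cases is treated in \cite{FHW}.

\section{Preliminaries}

\subsection{Further notation}\label{2s1}

We write the adjoint action as $(g,v)\mapsto gv$. We use the following
standard facts over a field $F$ of characteristic zero (see
\cite[Sections~2 and~3]{FL}).
\begin{enumerate}
\item[(a)] $V^\ss$ is the set where no $\Delta_i$ vanishes. For
$x\in V^\ss$ there is a unique $x'\in\fg_{-2}$ such that $(x,h,x')$ is an
$\mathfrak{sl}_2$-triple.
\item[(b)] $O\cap\fg_{\ge2}=V^\ss+\fg_{>2}$, and $U(F)x=x+\fg_{>2}(F)$ for
$x\in V^\ss(F)$.
\item[(c)] Every element of $O(F)$ is $G(F)$-conjugate to an element of
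$O\cap\fg_{\ge2}$. If $v$ and $gv$ both lie in this set, then $g\in Q$.
\end{enumerate}
The determinant of $(\operatorname{ad}v)^i:\fg_{-i}\to\fg_i$ is a relative
invariant with character $2\sum_{\beta\in R_i}\beta$. Hence $\kappa$ and
$s_0$ are indeed rational combinations of the $\chi_i$.

\subsection{The Euler--Poincar\'e measure}\label{2s2}

Let $F$ be a $p$-adic field. Let $H$ be a linear algebraic $F$-group such
that $H^0$ is reductive with anisotropic center, and put $\cH=H(F)$. The
parahoric subgroups of $H^0(F)$ generate an open normal subgroup $\cH'$ of
finite index in $\cH$. An Iwahori subgroup $I_0$ is part of a Tits system in
$\cH'$, whose Weyl group $W_a$ is a (possibly empty) product of affine Weyl
groups \cite{BT}. The Euler--Poincar\'e measure \cite[\S3]{Serre} is the
real multiple $\mu$ of a Haar measure such that
\begin{equation}\label{2e1}
\mu(I_0)=\frac1{[\cH:\cH']}\sum_{P\supset I_0}\frac{(-1)^{d(P)}}{[P:I_0]}.
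\end{equation}
Here $P$ runs over parahoric subgroups, and $d(P)$ is the dimension of the
facet of $P$.

A countable family of integers will be called \emph{summable} if it tends to
zero $p$-adically. It then has a sum in $\Z_p$, which is unchanged by
regrouping.

\begin{lem}\label{2l}
Let $I$ and $J$ be compact open subgroups of $\cH$. Then $\mu(J)\ne0$, and
the cardinalities of the $I$-orbits in $\cH/J$ form a summable family with
sum $1/\mu(J)$.
\end{lem}
\begin{proof}
First let $I=J=I_0$. Every coset of $\cH'$ has a representative normalizing
$I_0$. So the family consists of $[\cH:\cH']$ copies of the numbers
$q_w=|I_0wI_0/I_0|$, $w\in W_a$. As $q_w$ is divisible by $p^{\ell(w)}$, it
is summable. Put $\Sigma=\sum_wq_w\in\Z_p$. Then $\Sigma/[P:I_0]$ is the sum
of $q_w$ over the shortest coset representatives modulo the Weyl group of
$P$. We claim that
\[ \sum_{P\supset I_0}(-1)^{d(P)}\,\Sigma/[P:I_0]=1. \]
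Both sides are multiplicative, so we may assume that $W_a$ is irreducible,
with set $B$ of simple reflections. Let $D\subsetneq B$ be the descent set
of $w$. The coefficient of $q_w$ is $\sum(-1)^{|B|-|B'|-1}$, taken over the
proper subsets $B'$ of $B$ disjoint from $D$. This is $0$ if $w\ne1$ and $1$
if $w=1$. The claim follows, and with \eqref{2e1} it proves the lemma for
$I=J=I_0$.

Let $I'\subset I$ have index $N$. An $I$-orbit of size $m$ splits into at
most $N$ orbits of $I'$, whose sizes are integral multiples of $m/N$. Thus
summability and the sum are the same for $I$ and $I'$. Let $J'\subset J$
have index $N$. The preimage in $\cH/J'$ of an $I$-orbit of size $m$ has
$Nm$ elements, and it splits into orbits whose sizes are multiples of $m$.
Thus summability is the same for $J$ and $J'$, and the sum is multiplied by
$N$. Any two compact open subgroups are commensurable, so the lemma follows.
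\end{proof}

For example, let $\cH=\PGL(2,F)$ and $I=J=\PGL(2,\fO)$. The orbits are the
spheres in the tree, and $1+(q+1)(1+q+q^2+\cdots)=2/(1-q)$.

\section{Local orbital zeta functions}\label{3s}

Throughout this section $F$ is a $p$-adic field with prime element $\pi$,
and we assume the following.

\begin{cond}\label{3c}
The residue characteristic satisfies $p>3c$.
\end{cond}

\subsection{Orbits and parameters}\label{3s1}

For $z\in X_\R$ and $a\in\R$ we have the Moy--Prasad lattice
\[
\fg_{z,a}=\pi^{\lceil a\rceil}\operatorname{Lie}M_0(\fO)\oplus
\bigoplus_{\alpha\in R}\pi^{\lceil\alpha(z)+a\rceil}\fg_\alpha(\fO),
\]
and we put $\fg_{z,a+}=\bigcup_{b>a}\fg_{z,b}$. Their intersections with
$\fl$ and $V$ are denoted by $\fl_{z,a}$, $V_{z,a}$, and so on. We identify
$X_\R$ with an apartment of the extended building in such a way that
$\lambda(\pi)$ translates by $\lambda\in X$. Let $K_z\subset L(F)$ be the
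parahoric subgroup at $z$ and $K_z^+$ its pro-unipotent radical. Thus
$K=K_0$ equals $L(\fO)$, and for $\lambda\in X$ we have
$K_\lambda=\lambda(\pi)K\lambda(\pi)^{-1}$ and
$V_{\lambda,0}=\lambda(\pi)V(\fO)$.

The next lemma is essentially contained in \cite{DeBacker}.

\begin{lem}\label{3l1}
Every $L(F)$-orbit in $V^\ss(F)$ contains a point $x$ such that $x$ and $x'$
belong to $\fg_{\eta,0}$ for some $\eta\in X_\Q$.
\end{lem}
\begin{proof}
The triple $(x,h,x')$ comes from a homomorphism $\phi:\SL(2)\to G$ over $F$.
Let $F^{\mathrm{ur}}$ be the maximal unramified extension and
$\fO^{\mathrm{ur}}$ its ring of integers. The group generated by
$\phi(\SL(2,\fO^{\mathrm{ur}}))$ and the Galois group has bounded orbits in
the building of $G$ over $F^{\mathrm{ur}}$. Hence it fixes a point $y$,
which lies in the building over $F$. By \cite[1.7.6]{BT}, $\phi$ extends to
a homomorphism from $\SL(2)$ over $\fO$ to the smooth stabilizer scheme of
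$y$. Therefore $x,x'\in\fg_{y,0}$.

By the Iwasawa decomposition we may assume, after moving $x$ by $L(F)$, that
$y=n\eta$ with $n\in U(F)$ and $\eta\in X_\R$. Choose $a\in\fO^\times$ whose
image in $k^\times$ has order greater than $2c$. Since $h(a)$ fixes $\eta$
and $y$, the element $n^{-1}h(a)nh(a)^{-1}$ fixes $\eta$. Suppose that
$n\in\exp\fg_{\ge i}$ has the component $Z$ in $\fg_i$, where
$1\le i\le 2c-2$. The component of that element is $(a^i-1)Z$, and $a^i-1$
is a unit, so $Z\in\fg_{\eta,0}$. Multiplying $n$ on the right by an element
of $U(F)$ fixing $\eta$, we can make $Z=0$. Induction on $i$ gives $y=\eta$.
Finally, the condition $x,x'\in\fg_{\eta,0}$ is a system of rational linear
inequalities, so it has a rational solution.
\end{proof}

We fix such $x$ and $\eta$. Put
$\bar R=\{\alpha\in R\mid\alpha(\eta)\in\Z\}$ and $\bar R_i=\bar R\cap R_i$.
Let $\bar G\supset\bar L\supset M_0$ be the split groups with roots $\bar R$
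and $\bar R_0$, and let $\bar V\subset V$ be the sum of the root spaces for
$\bar R_2$. The Weyl group of $\bar L$ is $\bar W$. Choose $e\ge1$ with
$e\eta\in X$. Conjugation by $(e\eta)(\pi^{1/e})^{-1}$, followed by
reduction, gives identifications
\[ K_\eta/K_\eta^+=\bar L(k),\qquad V_{\eta,0}/V_{\eta,0+}=\bar V(k). \]
Let $\bar x\in\bar V(k)$ be the image of $x$.

\begin{lem}\label{3l2}
We have $K_\eta^+x=x+V_{\eta,0+}$. Moreover,
\[
[\fl(k),\bar x]=V(k),\qquad[\bar\fl(k),\bar x]=\bar V(k),\qquad
\ord\Delta_i(x)=\chi_i(\eta).
\]
\end{lem}
\begin{proof}
By the representation theory of $\mathfrak{sl}_2$, the endomorphism
$D=\operatorname{ad}x\operatorname{ad}x'$ of $V$ satisfies
$\prod_{j=1}^{c-1}(D-j(j+1))=0$. It preserves $V_{\eta,a}$, and the numbers
$j(j+1)$ are units. So $D$ is invertible on this lattice, and
$[\fl_{\eta,a},x]=V_{\eta,a}$ for all $a$. The first assertion follows by
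successive approximation along the Moy--Prasad filtration of $K_\eta^+$.

The same identity holds for the reduction of the triple, which lies in
$\bar\fg(k)$. This gives the next two assertions. In particular, $\bar x$
has an open orbit in $V$ over $k$. The reduction of $\Delta_i$ is a non-zero
relative invariant, so it does not vanish at $\bar x$. This is the last
assertion.
\end{proof}

Any lift of $\bar x$ to $\bar V$ in characteristic zero lies in $V^\ss$. Its
triple lies in $\bar\fg$, by the uniqueness in Section~\ref{2s1}(a). Thus
$h$ is a Dynkin cocharacter of $\bar G$. Under Condition~\ref{3c} the
Dynkin--Kostant theory holds over $k$, the cocharacter $h$ is associated
with $\bar x$, and the component groups of centralizers have order prime to
$p$ (see \cite{Jantzen}).

We now use the theory of split elements (\cite[\S5]{Shoji}, \cite{BS}),
transported to the Lie algebra by the exponential map. It shows that the
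geometric $\bar G$-orbit of $\bar x$ contains a $k$-point $x_0$ with the
following property.
\begin{equation}\label{3e1}
\parbox{0.8\textwidth}{The number of points of the Springer fiber of $x_0$
over $\mathbb F_{q^n}$ is a fixed polynomial in $q^n$ for all $n\ge1$.}
\end{equation}
The only exception occurs if $\bar G$ has a factor $E_8$ in which $\bar x$
has type $E_8(b_6)$, and $q\equiv2\pmod3$. In that case we leave $\sigma$
undefined.

Conjugating by $\bar G(k)$, we may assume that $x_0\in\bar V(k)$ and
$\bar x=gx_0$ with $g\in\bar L(\bar k)$. Then $g^{-1}\Fr(g)$ fixes $x_0$.
Let $\sigma$ be its semisimple part, which lies in the same component of the
stabilizer. We conjugate $\sigma$ by $\bar L(\bar k)$ into $M_0(\bar k)$,
take its Teichm\"uller lift to the Witt ring $W(\bar k)$, and fix an
embedding of that ring into $\C$. The resulting element of $M_0(\C)$ is
again called $\sigma$. The results below hold for any choices made here.

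\subsection{Cells}\label{3s2}

We set
\[ \cX=\{lK\in L(F)/K\mid l^{-1}x\in V(\fO)\}. \]
For $\nu=\eta-\lambda$ with $\lambda\in X$, let $\cX(\nu)$ be the
intersection of $\cX$ with $K_\eta\lambda(\pi)K/K$. By the affine Bruhat
decomposition, $\cX$ is the disjoint union of the finite sets $\cX(\nu)$ for
$\nu\in\bar W\bsl(\eta+X)$. By Lemma~\ref{3l2},
\begin{equation}\label{3e2}
\ord\Delta_i(l^{-1}x)=\chi_i(\nu)\qquad(lK\in\cX(\nu)).
\end{equation}

Let $P_\nu\subset\bar L$ be the parabolic subgroup whose roots satisfy
$\alpha(\nu)\ge0$. Let $\bar V_\nu\subset\bar V$ be the sum of the root
spaces with $\beta(\nu)\ge0$. We define the Hessenberg variety
\[ Y_\nu=\{g\in\bar L/P_\nu\mid g^{-1}\bar x\in\bar V_\nu\}. \]
For $a\in\R$ let $n(a)$ be the number of integers $m$ with $a<m<0$, and put
\[ e(\nu)=\sum_{\alpha\in R_0}n(\alpha(\nu))-\sum_{\beta\in R_2}n(\beta(\nu)). \]
The following is the counting version of the construction in \cite{GKM}.

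\begin{lem}\label{3l3}
We have $|\cX(\nu)|=q^{e(\nu)}\,|Y_\nu(k)|$.
\end{lem}
\begin{proof}
The image of $K_\eta\cap K_\lambda$ in $\bar L(k)$ is $P_\nu(k)$. For each
root $\alpha$ there are $n(\alpha(\nu))$ integers strictly between
$\alpha(\eta)$ and $\alpha(\lambda)$ when $\alpha(\nu)<0$. Hence
\begin{align*}
[K_\eta:K_\eta\cap K_\lambda]
&=|(\bar L/P_\nu)(k)|\prod_{\alpha\in R_0}q^{n(\alpha(\nu))},\\
[V_{\eta,0+}:V_{\eta,0+}\cap V_{\lambda,0}]
&=\prod_{\beta\in R_2}q^{n(\beta(\nu))}.
\end{align*}
The number $|\cX(\nu)|$ is the first index times the probability that
$g^{-1}x\in V_{\lambda,0}$ for a Haar-random $g\in K_\eta$. Given the image
$\bar g$ of $g$, the point $g^{-1}x$ is uniformly distributed in a coset of
$V_{\eta,0+}$, by Lemma~\ref{3l2}. This coset meets $V_{\lambda,0}$ if and
only if $\bar g^{-1}\bar x\in\bar V_\nu$. The conditional probability is
then the inverse of the second index. The lemma follows.
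\end{proof}

\subsection{Hessenberg varieties}\label{3s3}

\begin{prop}\label{3p1}
Suppose that $\sigma$ is defined. The rational function
\begin{equation}\label{3e3}
\sum_{\nu'\in\bar W\nu}\;
\prod_{\substack{\alpha\in\bar R_0\\ \alpha(\nu')<0}}
\frac{\alpha(t)-q}{\alpha(t)-1}
\prod_{\substack{\beta\in\bar R_2\\ \beta(\nu')<0}}
\frac{\beta(t)-1}{\beta(t)-q}
\end{equation}
of $t\in M_0(\C)$ is regular at $\sigma$, and its value there is
$|Y_\nu(k)|$.
\end{prop}
\begin{proof}
\emph{Step 1.} Some $\bar L(\bar k)$-conjugate of $x_0$ is fixed by
$\sigma\in M_0(\bar k)$. Lift it to $\tilde x\in\bar V(W(\bar k))$ inside
the root spaces on which $\sigma$ is trivial. By Lemma~\ref{3l2} the orbit
map of $\tilde x$ is smooth. So $\tilde x$ defines a transversal section of
the bundle
\[ E=\bar L\times^{P_\nu}(\bar V/\bar V_\nu) \]
on $\bar L/P_\nu$. Its zero scheme is smooth and projective over
$W(\bar k)$, and $\sigma$ acts on it. Its special fiber is geometrically
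isomorphic to $Y_\nu$. Let $Y$ be its complex fiber. The two fibers have the
same cohomology as $\sigma$-modules.

For a Borel subgroup $B\supset M_0$ of $\bar G$ put
\[
Y_B=\{g\in\bar L/(\bar L\cap B)\mid g^{-1}\tilde x\in\operatorname{Lie}B\}.
\]
These schemes are smooth and projective for the same reason. They are open
and closed in the fixed locus of $h$ on the Springer fiber of $\tilde x$. By
\cite[Theorem~3.9]{DLP}, the homology of that fixed locus over $\C$ vanishes
in odd degrees and is spanned by algebraic cycles.

Choose $B$ to contain the roots with $\alpha(\nu)>0$, and those with
$\alpha(\nu)=0$ and $\alpha(h)>0$. Then
$\bar V\cap\operatorname{Lie}B=\bar V_\nu$, and $Y_B$ is a flag bundle over
$Y$. Hence the cohomology of $Y$ is also even and spanned by algebraic
cycles. By specialization the same holds over $\bar k$.

\emph{Step 2.} Form the varieties $Y_B$ and $Y_\nu$ over $k$ with the point
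$x_0$. The orbits of $\bar G\cap Q$ cut the Springer fiber of $x_0$ into
iterated affine bundles over the $Y_B$, one for each $\bar W$-orbit of Borel
subgroups $B$ (\cite[\S3]{DLP}, \cite[\S11]{Jantzen}). There is no odd
cohomology, so no eigenvalues cancel in the trace formula. Thus \eqref{3e1}
forces every Frobenius eigenvalue on $H^{2i}(Y_B)$ to be a power of $q$, and
by purity it is $q^i$. The operator $q^{-i}\Fr$ has finite order on the span
of the algebraic cycles, so it is the identity. The same then holds on
$H^{2i}(Y_\nu)$.

Passing from $x_0$ to $\bar x$ twists the Frobenius by $g^{-1}\Fr(g)$, which
acts on cohomology as $\sigma$ does. The traces of $\sigma$ are rational, so
$\sigma$ and $\sigma^{-1}$ need not be distinguished. We obtain
\begin{equation}\label{3e4}
|Y_\nu(k)|=\sum_iq^i\Tr(\sigma\mid H^{2i}(Y)).
\end{equation}

\emph{Step 3.} All cohomology of $Y$ has Hodge type $(i,i)$. Write
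$\lambda_y=\sum y^j\Lambda^j$, and let $\chi_\sigma$ denote the trace of
$\sigma$ on the coherent Euler characteristic. Then
\[
\sum_iy^i\Tr(\sigma\mid H^{2i}(Y))=\chi_\sigma(Y,\lambda_{-y}\Omega_Y)
=\chi_\sigma\Bigl(\bar L/P_\nu,\;\lambda_{-y}\Omega_{\bar L/P_\nu}\,
\frac{\lambda_{-1}E^*}{\lambda_{-y}E^*}\Bigr)
\]
as power series in $y$. The second equality follows from the conormal
sequence and the Koszul resolution.

The last class is equivariant under all of $M_0$. The fixed points of $M_0$
are the $P_{\nu'}$ with $\nu'\in\bar W\nu$. At $P_{\nu'}$ the tangent space
has the weights $\alpha\in\bar R_0$ with $\alpha(\nu')<0$, and $E$ has the
weights $\beta\in\bar R_2$ with $\beta(\nu')<0$. By the Atiyah--Bott formula
\cite{AB}, the Euler characteristic at a regular $t$ is \eqref{3e3} with $y$
in place of $q$. After multiplication by
$\prod_{\beta\in\bar R_2}(1-y\beta(t)^{-1})$ it becomes a polynomial in $y$
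whose coefficients are virtual characters of $M_0$. The numbers
$\beta(\sigma)$ are roots of unity, so this multiplier does not vanish at
$(y,t)=(q,\sigma)$. We may therefore specialize, and \eqref{3e4} completes
the proof.
\end{proof}

\subsection{Explicit formula}\label{3s4}

Partition the closed dominant chamber of $\bar W$ in $X_\R$ into finitely
many relatively open simplicial cones, on each of which every root has
constant sign. We may take each cone $C$ to be spanned by elements
$\nu_1,\dots,\nu_m$ of $X$, where $m\ge0$. The variety $Y_\nu$ is the same
for all $\nu\in C$, and we call it $Y_C$. We set
\[
B_C=(\eta+X)\cap\Bigl\{\sum_jt_j\nu_j\Bigm|0<t_j\le1\Bigr\}
\]
and
\[
d(\nu)=\sum_{\alpha\in R_0}\max(0,-\alpha(\nu))
-\sum_{\beta\in R_2}\max(0,-\beta(\nu)).
\]
Then
\begin{equation}\label{3e5}
e(\nu+\nu_j)=e(\nu)+d(\nu_j)\qquad(\nu\in C).
\end{equation}
Call $C$ \emph{admissible} if $\chi_i(\nu_j)\ge0$ for all $i$ and $j$, and
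$d(\nu_j)>0$ whenever all $\chi_i(\nu_j)$ vanish.

\begin{thm}\label{3t}
Assume Condition~\ref{3c}, and let $x$ be elliptic. Then
\[
Z_x(s)=\sum_{C\text{ \rm admissible}}|Y_C(k)|\;
\frac{\sum_{\nu\in B_C}q^{e(\nu)-s(\nu)}}
     {\prod_{j}\bigl(1-q^{d(\nu_j)-s(\nu_j)}\bigr)}.
\]
If $C$ is not admissible, then $B_C$ or $Y_C(k)$ is empty.
\end{thm}
\begin{proof}
Put $\cH=L_x(F)$ and $u_i=q^{-s_i}$. For $n\in\Z_{\ge0}^r$ let
$\cX_n\subset\cX$ be defined by $\ord\Delta_i(l^{-1}x)=n_i$ for all $i$. The
$\cH$-orbits in $\cX_n$ correspond to certain $K$-orbits in the set
\[ \{v\in V(\fO)\mid\ord\Delta_i(v)=n_i\text{ for all }i\}. \]
This set is compact and lies in $V^\ss(F)$, where $K$-orbits are open. Hence
$\cX_n$ is a finite union of orbits $\cH/J$ with $J$ compact open. By
\eqref{1e1}, the coefficient of $u^n$ in the power series $Z_x(s)$ is the
rational number
\[ z_n=\sum_J\frac1{\mu(J)}. \]

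The group $I=\cH\cap K_\eta$ preserves every cell, and by \eqref{3e2} the
set $\cX_n$ is the union of the cells $\cX(\nu)$ with $\chi_i(\nu)=n_i$.
Lemma~\ref{2l} shows that the sizes of these cells are summable. Together
with Lemma~\ref{3l3} it gives the identity
\begin{equation}\label{3e6}
z_n=\sum_C|Y_C(k)|\sum_{\substack{\nu\in C\cap(\eta+X)\\
\chi_i(\nu)=n_i\ (\forall i)}}q^{e(\nu)}\qquad\text{in }\Q_p.
\end{equation}

Suppose that $Y_C(k)$ is not empty and $\nu\in B_C$. Then the cells
$\cX(\nu+N\nu_j)$ are non-empty for all $N\ge0$, so $\chi_i(\nu_j)\ge0$ by
\eqref{3e2}. If all $\chi_i(\nu_j)$ vanish, these cells lie in a single
$\cX_n$. Their sizes are $|\cX(\nu)|\,q^{Nd(\nu_j)}$ by \eqref{3e5}, and
summability forces $d(\nu_j)>0$. Hence $C$ is admissible.

Every element of $C\cap(\eta+X)$ is uniquely of the form $\nu+\sum N_j\nu_j$
with $\nu\in B_C$ and integers $N_j\ge0$. Expand the asserted formula as a
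power series in $u$. The factors $(1-q^{d(\nu_j)})^{-1}$ that do not involve
$u$ equal the geometric series $\sum_Nq^{Nd(\nu_j)}$ in $\Q_p$. So the
coefficient of $u^n$ is a rational number equal to the right-hand side of
\eqref{3e6}. It is therefore $z_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{1t1}]
Let $\nu\in\eta+X$. A root takes an integral value at $\nu$ exactly when it
lies in $\bar R$. The functions $e$ and $s$ are $\bar W$-invariant. Hence
the terms of \eqref{1e2} in the orbit $\bar W\nu$ add up to
$q^{e(\nu)-s(\nu)}$ times \eqref{3e3}. Now apply Proposition~\ref{3p1} and
Theorem~\ref{3t}.
\end{proof}

\subsection{Descent to the elliptic case}\label{3s5}

Let $x\in V^\ss(F)$ be arbitrary, and let $A$ be the largest split torus in
the center of $L_x^0$. We may assume $A\subset M_0$. Let $G_A$ and $M$ be
the centralizers of $A$ in $G$ and $L$. The prehomogeneous vector space
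attached to $x$ in the split group $G_A/A$ is $(M/A,V^A)$, and $x$ is
elliptic there. Let $Z_x^A$ be its zeta function.

The group $M_x(F)$ is open of finite index in $L_x(F)$. We define $\mu$ on
$L_x(F)$ by giving $M_x(F)/A(F)$ its Euler--Poincar\'e measure and $A(\fO)$
volume $1$. For a generic cocharacter $a$ of $A$ put
\[
\psi=\sum_{\beta\in R_2,\ \beta(a)>0}\beta-
\sum_{\alpha\in R_0,\ \alpha(a)>0}\alpha .
\]

\begin{prop}\label{3p2}
We have $Z_x(s)=[L_x(F):M_x(F)]^{-1}\,Z_x^A(s-\psi)$.
\end{prop}
\begin{proof}
Let $N\subset L$ and $V_+\subset V$ be the parts on which $a$ has positive
weights, and let $v\in M(F)x$. The map $Z\mapsto[Z,v]$ from $\fn$ to $V_+$
is onto because $v$ is generic. It is injective because $L_v^0\subset M$.
Its determinant $j(v)$ is a relative invariant of $M$ with character $\psi$.
The map $n\mapsto nv$ from $N$ to $v+V_+$ is triangular for the grading by
$a$. It is therefore bijective, with Jacobian $j(v)$, and
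\[
\int_{N(F)}\one_{V(\fO)}(n^{-1}v)\,|n^{-1}v|^s\,\d n
=\one_{V^A(\fO)}(v)\,|v|^s\,|j(v)|^{-1}.
\]

Apply Lemma~\ref{3l1} in $G_A$ and then Lemma~\ref{3l2} in $G$. This shows
that $j$ and the restrictions of the $\Delta_i$ to $V^A$ are non-zero modulo
$p$. So they are unit multiples of monomials in the basic invariants of
$V^A$. The decomposition $L(F)=M(F)N(F)K$ now gives the formula.
\end{proof}

By Ranga Rao \cite{Rao}, an invariant measure on the $G(F)$-class of
$\exp x$ is given by
\[
f\mapsto\int_{L_x(F)\bsl L(F)}\int_{\fg_{>2}(F)}\int_{G(\fO)}
f(g^{-1}\exp(l^{-1}x+Z)g)\,|l^{-1}x|^{s_0}\,\d g\,\d Z\,\frac{\d l}{\d\mu},
\]
where $G(\fO)$ and $\fg_{>2}(\fO)$ have volume $1$. Under
Condition~\ref{3c} the exponential map is an isomorphism from $\fg_{>0}$ to
$U$ over $\fO$. Hence the value of this measure on $\one_{G(\fO)}$ is
$Z_x(s_0)$. Thus Theorem~\ref{3t} and Proposition~\ref{3p2} determine every
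unipotent orbital integral of the unit element.

\section{Shintani zeta functions}\label{4s}

From now on $F$ is a number field with adele ring $\A$, and $G$ is
semisimple.

\subsection{Zeta integral}\label{4s1}

\begin{cond}\label{4c}
The finite set $S$ contains the infinite places and all places of residue
characteristic at most $3c$.
\end{cond}

We fix a Haar measure on $L(F_S)$ and give $L(\fO_v)$ volume $1$ for
$v\notin S$. On $V$, $\fg_{>2}$ and $U$ we give the $\fO_v$-points volume
$1$ for $v\notin S$. We normalize their measures over $F_S$ so that the
rational points have covolume $1$ in the adelic points.

Fix an $L(F_S)$-orbit $\fo$ in $V^\ss(F_S)$. For a non-negative function
$\Phi_S\in C_c^\infty(\fo)$ put
$\Phi=\Phi_S\prod_{v\notin S}\one_{V(\fO_v)}$ and
\[
\theta(l)=\sum_{x\in V(F)}\Phi(l^{-1}x),\qquad
Z(\Phi,s)=\int_{L(F)\bsl L(\A)}|l|^{-s}\,\theta(l)\,\d l .
\]
Only points of $\fo$ contribute to $\theta$.

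\subsection{Zeta function}\label{4s2}

Let $x\in\fo\cap V(F)$. We give $L_x(F_S)$ the measure for which the
quotient measure on $\fo$ is $|v|_S^{-\kappa}\,\d v$. For $v\notin S$ we
give $L_x(\fO_v)=L_x(F_v)\cap L(\fO_v)$ volume $1$. Let $\mu_v$ and
$Z_{x,v}$ be the objects of Section~\ref{3s} over $F_v$. We define
\[
\xi^S(s;\fo)=\sum_{x\in L(F)\bsl(\fo\cap V(F))}\vol(L_x(F)\bsl L_x(\A))
\prod_{v\notin S}\mu_v(L_x(\fO_v))\,Z_{x,v}(s).
\]
For real $s$ we read this as a series of positive terms, with $Z_{x,v}$
given by its integral, and we allow the value $+\infty$. For general
convergence results see \cite{FL}. We will prove what we need directly.

\begin{lem}\label{4l}
We have
\[ Z(\Phi,s)=\xi^S(s;\fo)\int_\fo\Phi_S(v)\,|v|_S^{s-\kappa}\,\d v \]
for real $s$, and for complex $s$ such that $Z(\Phi,\Re s)$ is finite.
\end{lem}
\begin{proof}
By the product formula, $|l|^{-s}=|l^{-1}x|^s$ for $x\in V^\ss(F)$. Hence
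the orbit of $x$ contributes
\[
\vol(L_x(F)\bsl L_x(\A))\int_{L_x(\A)\bsl L(\A)}\Phi(l^{-1}x)\,|l^{-1}x|^s\,\d l,
\]
and this integral is a product over the places.
\end{proof}

If $L_x$ is finite, then $\mu_v$ has total mass $1$. We obtain \eqref{1e3},
where $c_\fo$ is the total mass of $L_x(F_S)$.

\section{The geometric side of the trace formula}\label{5s}

\subsection{Unipotent contribution}\label{5s1}

Let $\bK$ be the standard maximal compact subgroup of $G(\A)$. It has
$\bK_v=G(\fO_v)$ at the finite places and contains rational representatives
of the Weyl group. We give it volume $1$ and use the measure
$\d g=\delta_Q(l)^{-1}\,\d n\,\d l\,\d k$ for $g=nlk$.

Fix a regular dominant $T_1\in X_\R$ and put $T=tT_1$ with $t$ large. Let
$F(g,T)$ be the characteristic function of Arthur's truncated Siegel set in
$G(F)\bsl G(\A)$ \cite[\S6]{Arthur1}. It increases to $1$ as $t\to\infty$.
It vanishes if $\varpi(H_0(\delta g)-T)>0$ for some $\delta\in G(F)$ and
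some fundamental weight $\varpi$ (see \cite[\S3.6]{LW}).

We extend $f\in C_c^\infty(G(F_S))$ by the unit elements outside $S$. By
\cite[Theorem~4.2]{Arthur2} there are a polynomial $J_O^T(f)$ and
$\varepsilon>0$ such that
\begin{equation}\label{5e1}
\int_{G(F)\bsl G(\A)}F(g,T)\sum_{v\in O(F)}f(g^{-1}\exp(v)g)\,\d g
=J_O^T(f)+O(e^{-\varepsilon t}).
\end{equation}
By \cite[Corollary~8.4]{Arthur2}, written with the $T$-dependent weighted
orbital integrals of \cite[Sections~1.1 and~2.4]{HW},
\begin{equation}\label{5e2}
J_O^T(f)=\sum_{M\supset M_0}\frac{|W_0^M|}{|W_0^G|}\sum_{u'}
a^M(S,u')\,J_M^T(u',f).
\end{equation}
Here $u'$ runs over the unipotent elements of $M(F)$, modulo
$M(F_S)$-conjugacy, whose geometric class induces $O$. The distribution
$J_M^T(u',\cdot)$ is an integral over the $\bK_S$-conjugates of the product
of the class of $u'$ with $N(F_S)$, for any parabolic subgroup $MN$. We have
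$a^M(S,1)=\vol_M$, the volume of $M(F)\bsl M(\A)^1$.

Fix $x\in V^\ss(F)$, $u=\exp x$ and $\fo=L(F_S)x$. Put
\[
\Phi_S(v)=\int_{\bK_S}\int_{\fg_{>2}(F_S)}f(k^{-1}\exp(v+Z)k)\,\d Z\,\d k .
\]
Following \cite{Rao}, we normalize the orbital integral by
\[ J_G(u,f)=\int_\fo\Phi_S(v)\,|v|_S^{s_0-\kappa}\,\d v . \]
The $G(F_S)$-class of $u$ is open in $\exp\overline O(F_S)$, where
$\overline O$ is the Zariski closure. So we can choose $f$ as follows.

\begin{cond}\label{5c}
We have $f\ge0$ and $f(u)>0$, and the support of $f$ meets
$\exp\overline O(F_S)$ only in the class of $u$.
\end{cond}

Then $\Phi_S$ is supported in $\fo$, by (b) and (c) of Section~\ref{2s1}.
Put
\[ \cK(g)=\sum_{v\in(O\cap\fg_{\ge2})(F)}f(g^{-1}\exp(v)g). \]
By (c), the left-hand side of \eqref{5e1} is the integral of
$F(g,T)\cK(g)$ over $Q(F)\bsl G(\A)$. By (b), and because unipotent groups
have Tamagawa number $1$, integration over $U(F)\bsl U(\A)$ turns the sum
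over $\fg_{>2}(F)$ into the integral over $\fg_{>2}(\A)$. A change of
variables then gives
\begin{equation}\label{5e3}
\delta_Q(l)^{-1}\int_{U(F)\bsl U(\A)}\int_\bK\cK(nlk)\,\d k\,\d n
=|l|^{-s_0}\,\theta(l).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{1t2}(i)]
By the hypothesis and Condition~\ref{5c}, the only non-zero term in
\eqref{5e2} is $a^G(S,u)J_G(u,f)$. Let $t\to\infty$ in \eqref{5e1}. By
monotone convergence and \eqref{5e3}, this term equals $Z(\Phi,s_0)$. By
Lemma~\ref{4l} it is $\xi^S(s_0;\fo)J_G(u,f)$, and $J_G(u,f)>0$.
\end{proof}

\subsection{Weight factor}\label{5s2}

Now assume that $\fg_1=0$ and that $Q$ is maximal. Then
$U=\exp\fg_{\ge2}$, $s_0=\kappa$ and $r=1$, and $s_0$ is a positive multiple
of the fundamental weight of $Q$. We use $s_0$ as the coordinate on $\fa_L$.
This fixes the measure on $\fa_L$ and the number $\vol_L$. We scale $T_1$ so
that $s_0(T_1)=1$.

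\begin{lem}\label{5l}
There is $c_0\in\Q^\times$, independent of $S$, such that
\[
J_L^T(1,f)=2\int_{V(F_S)}\Phi_S(v)\,\bigl(\log|v|_S^{s_0}+t\bigr)\,\d v
\]
whenever $S$ satisfies Condition~\ref{4c} and $|c_0|_S=1$.
\end{lem}
\begin{proof}
We recall the construction of \cite[\S\S3--5]{Arthur3} in corank one. Let
$\Lambda$ be an irreducible representation over $\Q$ with highest weight
$ms_0$, $m>0$, and highest weight vector $\phi$. The longest Weyl element
$w_0$ sends $h$ to $-h$. Thus the line through $\phi^-=\Lambda(w_0)\phi$ is
stabilized by the opposite group $Q^-$. Choose $\bK_v$-invariant norms for
which $\phi$ and $\phi^-$ have norm $1$.

For $n\in U$ and $a\ne1$ close to $1$, define $n_a\in U$ by
$n_a^{-1}h(a)n_a=h(a)n$. The weight for the semisimple element $h(a)$ is
$m^{-1}\log\|\Lambda(n_a^{-1})\phi^-\|_S+2t$. Let $N$ be the least integer
for which
\[ W(a,n)=(a-1)^N\Lambda(n_a^{-1})\phi^- \]
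is regular at $a=1$. Arthur's correction term removes the pole. Since
$|2|_S=1$, the normalizations in \cite{Arthur3} and \cite{HW} both give
\[
J_L^T(1,f)=\int_{\bK_S}\int_{U(F_S)}f(k^{-1}nk)
\bigl(m^{-1}\log\|W(1,n)\|_S+2t\bigr)\,\d n\,\d k .
\]

Let $n\in U\cap\exp O$ with $W(1,n)\ne0$. The stabilizer $Q'$ of the line
through $W(1,n)$ is the limit of the parabolic subgroups $n_a^{-1}Q^-n_a$,
whose radicals contain $h(a)n$. Hence $n$ lies in the unipotent radical of
$Q'$. As $Q'$ is conjugate to $Q$, property (c) gives $Q'=Q$. Thus
$W(1,n)=p(n)\phi$ for a polynomial $p\ne0$ over $\Q$.

For $l\in L$ we have $(lnl^{-1})_a=ln_al^{-1}$, so $p$ transforms under $L$
by the character $2ms_0$. For $n'\in U$ we have
\[ W(a,h(a)^{-1}n'^{-1}h(a)\,nn')=\Lambda(n'^{-1})W(a,n), \]
so $p$ is invariant under conjugation by $U$. Hence $p(\exp(v+Z))$ is a
constant $c_0$ times a power of $\Delta_1(v)$, and
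$\|W(1,\exp(v+Z))\|_S=|c_0|_S\,|v|_S^{2ms_0}$.
\end{proof}

We let $S_0$ consist of the places in Condition~\ref{4c} and the places at
which one of the finitely many numbers $c_0$ attached to $G$ is not a unit.

\subsection{The constant term}\label{5s3}

Replacing the truncation by a damping factor on the canonical parabolic
subgroup is the method of \cite{Hoffmann,HW}. The estimates it requires can
be avoided here by using positivity.

\begin{proof}[Proof of Theorem~\ref{1t2}(ii)]
The group $L$ has index $2$ in its normalizer. By the hypothesis,
Condition~\ref{5c} and Lemma~\ref{5l}, the expansion \eqref{5e2} reads
$J_O^T(f)=Ct+B$, where
\begin{align*}
C&=\vol_L\int_\fo\Phi_S(v)\,\d v,\\
B&=a^G(S,u)\int_\fo\Phi_S(v)\,\d v
+\vol_L\int_\fo\Phi_S(v)\log|v|_S^{s_0}\,\d v.
\end{align*}
Put $\rho(g)=s_0(H_Q(g))$, and for large $b\le t$ set
\[
I(t,b)=\int_{Q(F)\bsl G(\A),\ \rho(g)\le b}F(g,tT_1)\,\cK(g)\,\d g .
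\]
Since $F(g,tT_1)$ vanishes for $\rho(g)>t$, equation \eqref{5e1} says that
\begin{equation}\label{5e4}
I(t,t)=Ct+B+O(e^{-\varepsilon t}).
\end{equation}
We claim that, after decreasing $\varepsilon$,
\begin{equation}\label{5e5}
I(t,t)-I(t,b)\ge C(t-b)-O(e^{-\varepsilon b}),
\end{equation}
uniformly in $t$.

Write $l=a_\rho m$, where $m\in L(\A)^1$, and $a_\rho\in h(\R_{>0})$
satisfies $|a_\rho|^{s_0}=e^\rho$. Fix a small $\delta>0$. Let
$\Omega_\rho\subset L(F)\bsl L(\A)^1$ be the image of the part of a Siegel
set on which $\|H_0(m)\|\le\delta\rho$. Its complement has volume
$O(e^{-\varepsilon\rho})$.

Let $b\le\rho\le t$, let $m$ lie in this part of the Siegel set, and let
$g=na_\rho mk$. Then $H_0(g)=\rho T_{1,L}+H_0(m)$, where $T_{1,L}$ is the
projection of $T_1$ to $\fa_L$. The difference $T_1-T_{1,L}$ is a
combination of the simple coroots of $L$ with strictly positive
coefficients. So, if $\delta$ is small, we have
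$\varpi(H_0(g))\le\rho\,\varpi(T_1)$ for every fundamental weight $\varpi$,
and the simple root outside $L$ is positive on $H_0(g)$. Hence
$F(g,tT_1)=1$ for all $n$ and $k$.

On the same set, $a_\rho$ acts on $V$ by a scalar growing exponentially in
$\rho$, with determinant of norm $e^\rho$. For small $\delta$ the Poisson
summation formula therefore gives
\[
e^{-\rho}\,\theta(a_\rho m)=\int_\fo\Phi_S(v)\,\d v+O(e^{-\varepsilon\rho}).
\]
Now discard the rest of the non-negative integrand in $I(t,t)-I(t,b)$, use
\eqref{5e3}, and integrate over $m\in\Omega_\rho$ and $b\le\rho\le t$. This
proves \eqref{5e5}.

Since $I(t,b)$ increases with $t$, we deduce from \eqref{5e4} and
\eqref{5e5} that
\[
Cb+B-O(e^{-\varepsilon b})\le I(b,b)\le I(t,b)\le Cb+B+O(e^{-\varepsilon b}).
\]
Letting $t\to\infty$ and using \eqref{5e3}, we get
\[
N(b):=\int_{L(F)\bsl L(\A),\ |l|^{s_0}\le e^b}|l|^{-s_0}\theta(l)\,\d l
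=Cb+B+O(e^{-\varepsilon b}).
\]
By the product formula and the compactness of the support of $\Phi$, we have
$N(b)=0$ for $b$ sufficiently negative. Hence, for $\Re z>0$,
\[ Z(\Phi,(1+z)s_0)=z\int_\R e^{-zb}N(b)\,\d b . \]
The right-hand side continues meromorphically to $\Re z>-\varepsilon$ and
equals $C/z+B+O(z)$. By Lemma~\ref{4l} the left-hand side is
\[ \xi^S((1+z)s_0;\fo)\int_\fo\Phi_S(v)\,|v|_S^{zs_0}\,\d v . \]
The last integral is entire and positive at $z=0$. Dividing by it and
inserting the values of $B$ and $C$, we obtain the theorem.
\end{proof}

\subsection{Application}\label{5s4}

\begin{prop}\label{5p}
Suppose that $\fg_1=0$, that $Q$ is maximal, and that over $\bar F$ the
generic stabilizer lies in no proper parabolic subgroup of $L$. Then, for
$x$ outside a thin subset of $V^\ss(F)$, the hypothesis of
Theorem~\ref{1t2}(ii) holds for all sufficiently large $S$.
\end{prop}
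\begin{proof}
Let $P=MN$ be a proper parabolic subgroup containing $M_0$, and let $O'$
induce $O$. There are finitely many such data. By \cite[Theorem~1.3]{LS} the
set
\[ E_x=\{g\in G/P\mid g^{-1}x\in O'+\fn\} \]
is finite, and the centralizer of $x$ acts transitively on it. The unipotent
radical of the centralizer is connected, so $L_x$ acts transitively as well.
Thus the sets $E_x$ are the fibers of a geometrically connected finite
\'etale cover of $V^\ss$.

Suppose that its degree is greater than $1$. For $x$ outside a thin set, the
Galois group of $F$ acts transitively on $E_x$. Some element then has no
fixed point. By the Chebotarev theorem there is a place $v$ with
$E_x(F_v)=\emptyset$. If $v\in S$, the class of $u$ does not meet
$\exp(O'(F_S))N(F_S)$.

Suppose that the degree is $1$, and let $P'$ be the parabolic subgroup given
by the point of $E_x$. The set $O'+\fn$ is stable under scalars, so $P'$ is
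normalized by the image of $h$ as well as by $L_x$, and it contains both.
Then $P'\cap L$ is a parabolic subgroup of $L$ containing $L_x$, so
$L\subset P'$. Since $x\in\operatorname{Lie}P'$, we get $P'=Q$ and
$O'=\{0\}$.
\end{proof}

\begin{exa}\normalfont
For $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$, the space $V$ consists of binary
cubic forms, pairs of ternary quadratic forms, and quadruples of alternating
matrices of degree $5$. The generic stabilizer is the symmetric group $S_n$
with $n=3,4,5$, and the rational orbits correspond to the \'etale algebras
of degree $n$ (see \cite{WY}). The group $S_n$ acts irreducibly on the
natural module of each simple factor of $L$, so Proposition~\ref{5p}
applies. The sum \eqref{1e3} runs over the algebras with prescribed
completions at $S$.

For $E_8(a_7)$ the lattice $X$ consists of the vectors
$(a_1,\dots,a_4;b_1,\dots,b_5)$ in $\Z^9$ modulo
$(-2,\dots,-2;1,\dots,1)$, and
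\[
R_0=\{a_i-a_j,\ b_i-b_j\mid i\ne j\},\qquad R_2=\{a_i+b_j+b_l\mid j<l\}.
\]
The character of the discriminant is $s_0=10\sum a_i+16\sum b_j$. By
\cite{Bhargava}, formula \eqref{1e2} then counts, with the usual weights,
the quintic rings with a sextic resolvent in a given local algebra.
\end{exa}

\appendix

\section{Binary quadratic forms}

We check Theorem~\ref{1t1} against two known cases. In both of them $r=1$,
and we write $s$ for $s_1$.

For the subregular class of $\SO(5)$ we have $L=\GL(1)\times\PGL(2)$ and
$\nu=(a,b)$, with $R_0=\{\pm b\}$, $R_2=\{a+b,\,a,\,a-b\}$ and $\chi_1=2a$.
Put $w=q^{-s}$.

For an unramified anisotropic form, $\eta=0$ and $\sigma=(-1,-1)$. The terms
of \eqref{1e2} vanish unless $a\ge|b|$, and
\[
Z_x(s)=\sum_{a\ge0}w^{2a}\Bigl(1+(q+1)\sum_{b=1}^aq^{b-1}\Bigr)
=\frac{1+w^2}{(1-w^2)(1-qw^2)}.
\]
For a ramified form, $\eta=(\frac12,\frac12)$, and
\[
Z_x(s)=\sum_{\substack{a,b\in\frac12+\Z\\ a\ge|b|}}w^{2a}q^{|b|-1/2}
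=\frac{2w}{(1-w^2)(1-qw^2)}.
\]
For a split form, Proposition~\ref{3p2} gives
$Z_x(s)=\frac12(1-qw^2)^{-1}$. Up to factors independent of $s$, these are
the Euler factors in \cite[Section~4.5]{HW}.

\section{Binary cubic forms}

For $G_2(a_1)$ we have $L=\GL(2)$ and $\nu=(a,b)$, with $R_0=\{\pm(a-b)\}$,
$R_2=\{2a-b,\,a,\,b,\,2b-a\}$ and $\chi_1=2(a+b)$. Put $w=q^{-2s}$.

Let $x$ be unramified with $N$ roots over $k$, so that $\eta=0$. For
dominant $\nu$, the variety $Y_\nu$ is non-empty in three cases. If
$a=b\ge0$, it is a point and $e(\nu)=0$. If $b<a\le2b$, it is a projective
line and $e(\nu)=a-b-1$. If $a>2b\ge0$, it is the set of roots and
$e(\nu)=b$. Hence
\[
Z_x(s)=\frac{1+w^3}{(1-w^2)(1-qw^3)}+\frac{Nw}{(1-w)(1-qw^3)}
=\frac{1+(N-1)w+w^2}{(1-w)(1-qw^3)}.
\]
For a totally ramified form, $\eta=(\frac23,\frac13)$. With $m=2a-b$ and
$n=2b-a$ we get
\[
Z_x(s)=\sum_{\substack{m,n\ge0\\ m-n\equiv1\ (3)}}
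w^{m+n}q^{\lfloor|m-n|/3\rfloor}=\frac{w}{(1-w)(1-qw^3)}.
\]
These agree with the formulas of Datskovsky and Wright \cite{DW}.

\begin{thebibliography}{99}

\bibitem{Arthur1} J. Arthur, A trace formula for reductive groups I, Duke
Math. J. 45 (1978), 911--952.

\bibitem{Arthur2} J. Arthur, A measure on the unipotent variety, Canad. J.
Math. 37 (1985), 1237--1274.

\bibitem{Arthur3} J. Arthur, The local behaviour of weighted orbital
integrals, Duke Math. J. 56 (1988), 223--293.

\bibitem{Assem} M. Assem, Unipotent orbital integrals of spherical functions
on $p$-adic $4\times4$ symplectic groups, J. Reine Angew. Math. 437 (1993),
181--216.

\bibitem{AB} M. F. Atiyah and R. Bott, A Lefschetz fixed point formula for
elliptic complexes II, Ann. of Math. 88 (1968), 451--491.

\bibitem{BM} D. Barbasch and A. Moy, Local character expansions, Ann. Sci.
\'Ecole Norm. Sup. 30 (1997), 553--567.

\bibitem{BS} W. M. Beynon and N. Spaltenstein, Green functions of finite
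Chevalley groups of type $E_n$ $(n=6,7,8)$, J. Algebra 88 (1984), 584--614.

\bibitem{Bhargava} M. Bhargava, Higher composition laws IV, Ann. of Math.
167 (2008), 53--94.

\bibitem{BT} F. Bruhat and J. Tits, Groupes r\'eductifs sur un corps local
II, Publ. Math. IH\'ES 60 (1984).

\bibitem{Ch1} P.-H. Chaudouard, Sur certaines contributions unipotentes dans
la formule des traces d'Arthur, Amer. J. Math. 140 (2018), 699--752.

\bibitem{Ch2} P.-H. Chaudouard, Les contributions unipotentes dans la
formule des traces d'Arthur, arXiv:2612.35143.

\bibitem{DW} B. Datskovsky and D. J. Wright, The adelic zeta function
associated to the space of binary cubic forms II, J. Reine Angew. Math. 367
(1986), 27--75.

\bibitem{DeBacker} S. DeBacker, Parametrizing nilpotent orbits via
Bruhat--Tits theory, Ann. of Math. 156 (2002), 295--332.

\bibitem{DLP} C. De Concini, G. Lusztig and C. Procesi, Homology of the
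zero-set of a nilpotent vector field on a flag manifold, J. Amer. Math. Soc.
1 (1988), 15--34.

\bibitem{FHW} T. Finis, W. Hoffmann and S. Wakatsuki, The subregular
unipotent contribution to the geometric side of the Arthur trace formula for
the split exceptional group $G_2$, in: Geometric aspects of the trace
formula, Springer, 2018.

\bibitem{FL} T. Finis and E. Lapid, On the convergence of zeta functions of
prehomogeneous vector spaces, arXiv:2405.04153.

\bibitem{GKM} M. Goresky, R. Kottwitz and R. MacPherson, Purity of
equivalued affine Springer fibers, Represent. Theory 10 (2006), 130--146.

\bibitem{Hoffmann} W. Hoffmann, The trace formula and prehomogeneous vector
spaces, arXiv:1412.8673.

\bibitem{HW} W. Hoffmann and S. Wakatsuki, On the geometric side of the
Arthur trace formula for the symplectic group of rank 2, Mem. Amer. Math.
Soc. 255 (2018). Section numbers refer to the arXiv version of 2013.

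\bibitem{IS} T. Ibukiyama and H. Saito, On zeta functions associated to
symmetric matrices I, Amer. J. Math. 117 (1995), 1097--1155.

\bibitem{Jantzen} J. C. Jantzen, Nilpotent orbits in representation theory,
in: Lie theory, Progr. Math. 228, Birkh\"auser, 2004, 1--211.

\bibitem{LW} J.-P. Labesse and J.-L. Waldspurger, La formule des traces
tordue d'apr\`es le Friday Morning Seminar, CRM Monogr. Ser. 31, 2013.

\bibitem{LS} G. Lusztig and N. Spaltenstein, Induced unipotent classes,
J. London Math. Soc. 19 (1979), 41--52.

\bibitem{Mellit} A. Mellit, Poincar\'e polynomials of character varieties,
Macdonald polynomials and affine Springer fibers, Ann. of Math. 192 (2020),
165--228.

\bibitem{Nakagawa} J. Nakagawa, Orders of a quartic field, Mem. Amer. Math.
Soc. 122 (1996).

\bibitem{ODorney} E. O'Dorney, Reflection theorems of Ohno--Nakagawa type
for quartic rings and pairs of $n$-ary quadratic forms, preprint, 2022.

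\bibitem{Okounkov} A. Okounkov, Lectures on $K$-theoretic computations in
enumerative geometry, IAS/Park City Math. Ser. 24, 2017.

\bibitem{Rao} R. Ranga Rao, Orbital integrals in reductive groups, Ann. of
Math. 96 (1972), 505--510.

\bibitem{Saito1} H. Saito, Explicit formula of orbital $p$-adic zeta
functions associated to symmetric and hermitian matrices, Comment. Math.
Univ. St. Paul. 46 (1997), 175--216.

\bibitem{Saito2} H. Saito, Explicit form of the zeta functions of
prehomogeneous vector spaces, Math. Ann. 315 (1999), 587--615.

\bibitem{Serre} J.-P. Serre, Cohomologie des groupes discrets, in: Prospects
in mathematics, Ann. of Math. Stud. 70, 1971, 77--169.

\bibitem{Shoji} T. Shoji, Green functions of reductive groups over a finite
field, Proc. Sympos. Pure Math. 47, Part 1 (1987), 289--302.

\bibitem{Tsai} C.-C. Tsai, Inductive structure of Shalika germs and affine
Springer fibers, arXiv:1512.00445.

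\bibitem{WY} D. J. Wright and A. Yukie, Prehomogeneous vector spaces and
field extensions, Invent. Math. 110 (1992), 283--314.

\end{thebibliography}

\end{document}
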